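\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title{Sharp almost sure superdiffusivity for a Brownian polymer in a continuous Gaussian environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a one-dimensional Brownian polymer in a Gaussian field that is white in time and has spatial covariance $Q$. For every non-constant $Q$ that is non-increasing on $\R_+$, and at every temperature, we prove that almost surely the mean maximal displacement of the polymer is at least $c(t/\log\log t)^{2/3}$ for all large $t$. No decay of $Q$ is required. This bound cannot be improved: when $Q$ decays fast enough, it is attained infinitely often up to a constant, and the upper envelope of the displacement is of order $t^{2/3}(\log\log t)^{1/3}$.
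\end{abstract}

\section{Introduction}

The polymer studied here is built from two independent objects. The first is a one-dimensional Brownian motion $b$ started at $0$, with law $P_b$ and expectation $E_b$. The second is the environment, a centered Gaussian field $W$ on $\R_+\times\R$ with law $\Pp$ and covariance
\[
\E[W(t,x)W(s,y)]=(t\wedge s)\,Q(x-y),
\]
where $Q$ is a continuous covariance function. Between times $s$ and $t$ a path collects the energy $H_{s,t}(b)=\int_s^tW(du,b_u)$, and the polymer measure at inverse temperature $\beta>0$ is
\[
dG_t(b)=\frac{e^{\beta H_{0,t}(b)}}{E_b[e^{\beta H_{0,t}(b)}]}\,dP_b(b).
\]
We write $\la\cdot\ra_t$ for the expectation under $G_t$, and $S_t=\sup_{s\le t}|b_s|$.

This model was introduced by Rovira and Tindel \cite{RT}. For short-range correlations, $S_t$ is expected to be of order $t^{2/3}$. Building on Petermann's work on random walks \cite{Pe}, Bezerra, Tindel and Viens \cite[Theorem 1.1]{BTV} proved that
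\begin{equation}\label{btv}
\lim_{t\to\infty}\Pp\big(\la S_t\ra_t\ge t^{3/5-\varepsilon}\big)=1\qquad\text{for all }\varepsilon>0,
\end{equation}
provided $Q$ is positive, decreasing on $\R_+$, and $O(|x|^{-3-\theta})$ for some $\theta>0$. Lacoin \cite{La} removed the $\varepsilon$ and treated all nonnegative integrable $Q$. He also obtained the lower bound $3/(4+\theta)$ on the exponent when $Q(x)\asymp|x|^{-\theta}$ with $\theta<1$, and extended M\'ejane's upper bound $3/4$ \cite{Me} to this model. All these results hold in probability.

The exponent $2/3$ has been established for models with exact formulas or explicit invariant measures; see \cite{Jo,BQS,Se}. For solvable last passage percolation the tails of the displacement are known as well. The geodesic stays within distance $t^{2/3}/x$ of the diagonal with probability $e^{-\Theta(x^{3/2})}$ \cite{BB}, and it reaches distance $xt^{2/3}$ with probability $e^{-\Theta(x^3)}$ \cite{BSS,HS}.

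Our purpose is to find the optimal almost sure form of \eqref{btv}.

\begin{theorem}\label{T1}
Let $\beta>0$, and let $Q$ be non-constant and non-increasing on $\R_+$. There is $c>0$ such that
\begin{equation}\label{main1}
\liminf_{t\to\infty}\frac{\la S_t\ra_t}{t^{2/3}(\log\log t)^{-2/3}}\ge c\qquad\Pp\text{-almost surely}.
\end{equation}
Moreover, $\E\,G_t(S_t\le r)\le2\exp(-ct/r^{3/2})$ for all $t>0$ and $r\ge1$.
\end{theorem}

Our second result shows that even the power of $\log\log t$ in \eqref{main1} is the right one, and it gives the upper envelope too.

\begin{theorem}\label{T2}
There is a numerical constant $a_0$ with the following property. Assume in addition that $Q(x)=O(e^{-a|x|})$ with $a=a_0\beta\sqrt{Q(0)}$. Then there are constants $0<c<C<\infty$ such that, $\Pp$-almost surely,
\[
c\le\liminf_{t\to\infty}\frac{\la S_t\ra_t}{t^{2/3}(\log\log t)^{-2/3}}\le C,
\qquad
c\le\limsup_{t\to\infty}\frac{\la S_t\ra_t}{t^{2/3}(\log\log t)^{1/3}}\le C .
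\]
Moreover, for $t\ge C$ and $1\le x\le t^{1/4}$,
\begin{align}
e^{-Cx^{3/2}}&\le\Pp\big(\la S_t\ra_t\le t^{2/3}/x\big)\le Ce^{-cx^{3/2}},\label{tail1}\\
e^{-Cx^{3}}&\le\Pp\big(\la S_t\ra_t\ge xt^{2/3}\big)\le Ce^{-cx^{3}}.\label{tail2}
\end{align}
\end{theorem}

Theorem \ref{T2} applies at all temperatures if $Q$ has compact support or if $Q(x)=e^{-x^2}$. The latter covariance satisfies the assumptions of \cite{BTV}, so \eqref{main1} is, up to the constant, the best almost sure bound valid throughout their class. We do not prove the statements of Theorem \ref{T2} for polynomially decaying $Q$, beyond those contained in Theorem \ref{T1}, and we do not identify the constants.

Several ingredients come from earlier work. Gu and Quastel \cite{GQ}, in their proof that Brownian motion is invariant for the KPZ equation, express covariances of the free energy through the integral of $Q'$ along two polymers. They use the exchangeability of the polymers after they meet, and they observe that Brownian boundary data contribute a complementary term. For white noise this yields an identity. We replace it by two inequalities, valid for a fixed $Q$. The change of measure in Step 2 of Section \ref{S:block} is in the spirit of \cite{La}. The dyadic argument in Proposition \ref{P:trans} follows \cite{BSS}, and the idea of confining the path by a favorable corridor is used in \cite{BB}.

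Section \ref{S:prelim} collects the basic tools. Section \ref{S:strategy} discusses the hypotheses and reduces Theorem \ref{T1} to a lemma about a single time interval. Section \ref{S:inter} contains the two inequalities just mentioned, and Section \ref{S:block} proves the lemma. Sections \ref{S:fluct} and \ref{S:end} are devoted to Theorem \ref{T2}.

\section{Preliminaries; polymer kernels; Gaussian tools}\label{S:prelim}

The energies form a centered Gaussian field indexed by paths, with
\[
\E[H_{s,t}(\pi)H_{s,t}(\pi')]=\int_s^tQ(\pi_u-\pi'_u)\,du;
\]
see \cite[Section 2]{BTV}, where the opposite sign is used. We take jointly measurable versions, continuous in $t$. A relation that holds almost surely for each path, or for each endpoint, will be used for almost every path or endpoint, by Fubini's theorem.

Subtracting the constant $Q(\infty)$ from $Q$ removes a term of the energy that does not depend on the path. By Brownian scaling we may therefore assume from now on that
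\[
\beta=1,\qquad Q(0)=1,\qquad Q(\infty)=0 .
\]
The letters $c,C$ denote positive constants that may depend on $Q$ and change from line to line. For a time $T$ we always write
\[
L=T^{2/3},\qquad\sigma=L^2/T=T^{1/3}.
\]

Let $p_t$ be the $\mathcal N(0,t)$ density. Let $A_{s,t}(x,y)$ be the logarithm of the mean of $e^{H_{s,t}}$ under the Brownian bridge from $(s,x)$ to $(t,y)$, and let $G^{x\to y}_{s,t}$ be the corresponding polymer measure. Set
\[
Z_{s,t}(x,y)=p_{t-s}(y-x)e^{A_{s,t}(x,y)},\qquad g_{s,t}(x)=\log\int Z_{s,t}(x,y)\,dy .
\]
Given its positions at finitely many times, a polymer consists of independent polymer bridges, and the environments of disjoint time intervals are independent. We use three further properties.

\step{Shear.} For a deterministic continuous $\phi$, the fields $H(\cdot+\phi)$ and $H$ have the same covariance, hence the same law. In particular the law of $A_{s,t}$ is invariant under translations of $\R^2$. It is also invariant under $(x,y)\mapsto(-x,-y)$ and, by time reversal, under $(x,y)\mapsto(y,x)$.

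\step{Exchange and ordering.} Let $X,Y$ be independent polymers in the same environment, with $X_0\ge Y_0$. Write $\la\cdot\ra$ for their joint expectation, $\Delta=X-Y$, and $\tau$ for the first zero of $\Delta$. We consider two cases: the final points are fixed and ordered in the same way, or the two paths have the same terminal weight (possibly a point mass). Let $\tau'$ be the last zero of $\Delta$ in the first case, and the final time in the second.

Exchanging $X$ and $Y$ on $[\tau,\tau']$ preserves the reference measure, by the reflection principle, and it preserves $H(X)+H(Y)$. So it preserves the law of the pair. This remains true if both paths receive the same additional weight depending on their position at one time. There are two consequences. First, the path equal to $Y$ on $[\tau,\tau']$ and to $X$ elsewhere has the law of $X$ and lies above $Y$. Thus polymers are stochastically increasing in their endpoints; we call this \emph{ordering}. Second, if $f$ is odd and nonnegative on $\R_+$, the event $\{\tau<s<\tau'\}$ does not contribute to $\la f(\Delta_s)\ra$, so
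\begin{equation}\label{sign}
\la f(\Delta_s)\ra\ge\la f(\Delta_s)\1_{\tau>s}\ra\ge0 .
\end{equation}
The first inequality is an equality in the second case.

\step{Smoothing.} Convolve $W$ in space with a smooth, even, unimodal probability density of small support. The new covariance is smooth, takes values in $[0,1]$, and is still non-increasing on $\R_+$. As the support shrinks it tends uniformly to $Q$, and the energies converge in $L^2$, uniformly in the path. Hence partition functions and polymer probabilities converge.

\medskip
We also need two standard Gaussian facts.

\begin{lemma}\label{L:interp}
Let $\mu_1,\mu_2$ be finite measures, and let $H_1,H_2$ be jointly Gaussian centered fields on the corresponding spaces, with bounded variances. Suppose that the law of each field is fixed, while the cross covariance $C_r(\pi,\pi')=\E[H_1(\pi)H_2(\pi')]$ is a uniformly Lipschitz function of a parameter $r$. Put $F_i=\log\int e^{H_i}d\mu_i$, and let $X,Y$ be independent samples of the two Gibbs measures. If $\Psi$ is smooth, with derivatives of at most exponential growth, then in the sense of absolutely continuous functions
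\[
\frac d{dr}\E\,\Psi(F_1,F_2)=\E\big[\partial_1\partial_2\Psi(F_1,F_2)\,\la\partial_rC_r(X,Y)\ra\big].
\]
\end{lemma}

\begin{proof}
For finitely supported $\mu_i$ this is the Gaussian interpolation formula, in which only the cross covariances vary. In general, replace the $\mu_i$ by empirical measures and pass to the limit in the integrated identity. Jensen's inequality bounds all positive and negative moments of the partition functions uniformly.
\end{proof}

Taking $C_r=rC$ for $r\in[0,1]$ interpolates between an independent pair and a given pair. We will use this to bound covariances.

Next take $H_1=H_2=H$, a field with constant variance and covariance $C$. Call $\omega>0$ a \emph{weight} if $\log\omega$ is an $8$-Lipschitz function of $H$ for the supremum norm, and define a measure on pairs of paths by $\M(f)=\E[\omega\la f(X,Y)\ra]$.

\begin{lemma}\label{L:fe}
Let $d(\pi,\tilde\pi)=\sup_\gamma|C(\gamma,\pi)-C(\gamma,\tilde\pi)|$. The measure $\M$ has a density $w$ with respect to $\mu_1\otimes\mu_2$, and
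\[
|\log w(\pi,\pi')-\log w(\tilde\pi,\tilde\pi')|\le11\big(d(\pi,\tilde\pi)+d(\pi',\tilde\pi')\big).
\]
\end{lemma}

\begin{proof}
Put $\Theta(H)=\omega e^{-F_1-F_2}$, so that $\log\Theta$ is $10$-Lipschitz. By the Cameron--Martin formula,
\[
w(\pi,\pi')=\E\big[\Theta(H)e^{H(\pi)+H(\pi')}\big]=\mathrm{const}\cdot e^{C(\pi,\pi')}\,\E\,\Theta\big(H+C(\cdot,\pi)+C(\cdot,\pi')\big),
\]
and the bound follows.
\end{proof}

\begin{remark}\label{R:off}
Condition on the noise outside a time interval $I$, and apply the lemma to the energy collected in $I$, for which $d\le|I|$. Up to factors $e^{\pm22|I|}$, the conditional version of $\M$ is then a multiple of the measure obtained by switching off the noise in $I$. In particular $\E\,G_t\le e^{22t}P_b$.
\end{remark}

\section{Discussion of hypotheses and results; strategy of proof}\label{S:strategy}

With our normalization, the assumptions of the two theorems read as follows.

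\begin{hypothesis}\label{H1}
$Q$ is non-increasing on $\R_+$, with $Q(0)=1$ and $Q(\infty)=0$.
\end{hypothesis}

\begin{hypothesis}\label{H2}
In addition, $Q(x)=O(e^{-a_0|x|})$.
\end{hypothesis}

Hypothesis \ref{H1} is in force throughout. Its main role is to make \eqref{sign} applicable to $f=-Q'$. Long-range correlations then enter with a favorable sign, which is why Theorem \ref{T1} needs no decay rate. The constant $a_0$ is fixed in Proposition \ref{P:upper}.

Theorem \ref{T1} rests on the following estimate.

\begin{lemma}\label{L:block}
There are $c_1\in(0,\frac12)$ and $T_0$ such that, for all $T\ge T_0$,
\[
\E\,G^{0\to0}_{0,2T}\Big(\sup_sb_s>c_1T^{2/3}\Big)\ge c_1 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T1}, given Lemma \ref{L:block}]
Let $r\ge1$ and $T=\max(T_0,(2r/c_1)^{3/2})$. The variables
\[
\xi_j=G^{-r\to-r}_{2(j-1)T,\,2jT}\Big(\sup_sb_s>r\Big),\qquad j\ge1,
\]
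are independent, with means at least $c_1$. By ordering, a polymer bridge on the $j$th interval with endpoints in $[-r,r]$ leaves $[-r,r]$ with probability at least $\xi_j$. Conditioning on the positions at the times $2jT$ gives
\[
\sup_{u\ge t}G_u(S_u\le r)\le\prod_{j\le t/2T}(1-\xi_j).
\]
The right side has mean at most $2\exp(-ct/r^{3/2})$, which proves the second assertion. Since $\la S_u\ra_u\le r/2$ implies $G_u(S_u\le r)\ge1/2$, we also get
\begin{equation}\label{sb}
\Pp\big(\la S_u\ra_u\le r/2\text{ for some }u\ge t\big)\le4\exp(-ct/r^{3/2}).
\end{equation}
Take $t=2^k$ and $r=(ct/(2\log k))^{2/3}$. The bounds are summable in $k$, and the Borel--Cantelli lemma gives \eqref{main1}.
\end{proof}

Here is an outline of the rest of the argument. By Lemma \ref{L:interp}, the free energies of two polymers decorrelate, as their distance grows, at a rate given by $-\int Q'(\Delta_s)\,ds$. We show that a meeting contributes an amount of order one to this integral. To prove Lemma \ref{L:block} without knowing whether polymers meet, we insert a locally Brownian potential at time $T$, which supplies a contribution of order one when they have not met. The free energy is then at least as rough as a Brownian motion on the scale $L$. If bridges were confined to distances $o(L)$, however, it would converge after rescaling to a Lipschitz function.

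For Theorem \ref{T2}, the upper bound on the contribution of a meeting controls all fluctuations on the scales $L$ and $\sigma$. We can then force the polymer to follow a prescribed line for a time $nT$, at a cost $e^{-Cn}$ in probability.

\section{Interaction between two polymers}\label{S:inter}

In this section $Q$ is smoothed as in Section \ref{S:prelim}, and all constants are uniform as the smoothing is removed. Under the reference measure, $X+Y$ and $\Delta$ are independent given the endpoints. Both have the transition density $q_u=p_{2u}$.

\subsection{A lower bound}

Let $T\ge2$. Let $B$ be a centered stationary Gaussian process on $\R$, independent of $W$, with covariance $\Gamma(y)=(L-|y|)_+$, and put
\begin{equation}\label{Htilde}
\tilde H(\pi)=H_{0,2T}(\pi)+B(\pi_T).
\end{equation}
A \emph{loop} is a Brownian bridge on $[0,2T]$ from a point to itself. Fix $z_0$ such that $Q(z_0)<1/2$. Let $\mu_1,\mu_2$ be mixtures of loops for which $\Delta_0\ge z_0$, and define $\M$ from $\tilde H$ and a weight $\omega$.

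\begin{proposition}\label{P:lower}
There is $c_0\in(0,1]$, depending only on $Q$, such that
\[
\M\Big(\int_0^T-Q'(\Delta_s)\1_{\tau>s}\,ds\Big)\ge c_0\,\M(\tau\le T).
\]
\end{proposition}

\begin{proof}
The exchange on $[\tau,\tau']$ preserves $\M$ and $\tau$, and it maps $\{\Delta_{\tau+1}<0\}$ into $\{\Delta_{\tau+1}>0\}$. At the price of a factor $2$, we may thus count only the meetings with $\Delta_{\tau+1}\ge0$.

Fix $s\le T$ and $z\in(0,z_0]$, and put $u=s\wedge1$. Under $\mu_1\otimes\mu_2$, condition on $X+Y$ and on $\Delta$ outside $(s-u,s+1)$. Suppose that $\tau>s-u$, and that $\Delta_{s-u}=a$ and $\Delta_{s+1}=a'\ge0$. Up to a common factor, the density of $\tau$ at $s$ and the density of $\{\Delta_s\in dz,\ \tau>s\}$ are respectively
\[
\frac au\,q_u(a)\,q_1(a')\qquad\text{and}\qquad2q_u(a)e^{-z^2/4u}\sinh\Big(\frac{az}{2u}\Big)\,q_1(a'-z).
\]
The second is at least $\frac z2e^{-z^2/2}$ times the first. Indeed $q_1(a'-z)\ge e^{-z^2/4}q_1(a')$. If $u=1$, use $\sinh v\ge v$. If $u<1$, then $a=\Delta_0\ge z$, and we use $2e^{-v/2}\sinh v\ge v$ with $v=az/2u$.

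It remains to compare the conditional means of $w$. On $[s,s+1]$ the two conditioned versions of $\Delta$ are bridges to $a'$, from $0$ and from $z$. Couple them so that they differ by an affine function bounded by $z$, and couple the pieces on $[s-u,s]$ arbitrarily. The two pairs of paths differ during at most two units of time. Since $T\ge s$, they differ by at most $z$ at time $T$. As $0\le Q\le1$ and $\Gamma$ is $1$-Lipschitz, Lemma \ref{L:fe} shows that the values of $w$ differ by a factor at most $e^{C(1+z)}$.

Integrating over the conditioning, and then over $s$ and $z$, gives the result with the constant $c\int_0^{z_0}-Q'(z)\,ze^{-z^2/2-Cz}\,dz$. This stays bounded away from $0$ when the smoothing is removed, because $Q$ is continuous and $Q(z_0)<Q(0)$.
\end{proof}

\subsection{An upper bound}

Now let $X,Y$ be polymers on $[0,T]$ for the energy $H_{0,T}$, started at $r>0$ and at $0$. Their final points are either both free, or both pinned at the same place. Here $T>0$ is arbitrary, and the weight is normalized by $\E\omega=1$.

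\begin{proposition}\label{P:upper}
Under Hypothesis \ref{H2}, the quantity $J=\M\big(\int_0^T-Q'(\Delta_s)\1_{\tau>s}\,ds\big)$ is at most $C$. If the final points are free, then $J\le C\,\M(\Delta_T\le r/2)+Ce^{-cr}$.
\end{proposition}

\begin{proof}
In the free case, continue the paths after time $T$ as Brownian motions without noise. Fix an integer $\ell\ge1$ and $z\in(\ell-1,\ell]$. Let $j_s(z)$ be the density of $\{\Delta_s\in dz,\ \tau>s\}$ under $\M$.

\step{Step 1: comparison in a time window.} Let $u=8\ell$ and $I=[t_0,t_0+u]$, with $t_0+u\le T$ in the pinned case. We claim that
\begin{equation}\label{window}
j_{t_0+s}(z)\le e^{C\ell}\,\M(\tau\in I)
\end{equation}
if $s\in[\ell,2\ell]$, and also if $t_0=0$, $r\ge4\ell$ and $s\le\ell$. Here $C$ is a numerical constant.

By Remark \ref{R:off} we may fix the noise outside $I$ and switch it off in $I$. We may also condition on the paths up to time $t_0$, on the event $\tau>t_0$, and translate their positions at that time to $\pm D/2$ with $D>0$. What remains is a pair of Brownian motions whose final positions $y,y'$ are weighted by $\eta(dy)\eta(dy')$, with the \emph{same} positive measure $\eta$.

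Put $h=y-y'$ and $\tilde\eta(dy)=e^{-y^2/2u}\eta(dy)$. Note that $q_u(y+y')$ is proportional to $e^{-y^2/2u-y'^2/2u+h^2/4u}$. Up to a common factor, the density of $\Delta_{t_0+s}$ at $z$ and the mass of $\{\tau\in I\}$ are therefore $\iint k_i(h)\,\tilde\eta(dy)\tilde\eta(dy')$, $i=1,2$, where
\begin{align*}
k_1(h)&=q_s(D-z)q_{u-s}(h-z)e^{h^2/4u}
=\frac{e^{-D(D-2z)/4s}}{4\pi\sqrt{s(u-s)}}\exp\Big(-\frac{s(h-zu/s)^2}{4u(u-s)}\Big),\\
k_2(h)&=q_u(D+|h|)e^{h^2/4u}=q_u(D)e^{-D|h|/2u}.
\end{align*}
The formula for $k_2$ is the reflection principle.

Let $\eta_i=\tilde\eta([i,i+1))$. The second integral is at least $q_u(D)e^{-D/2u}\sum_i\eta_i^2$. Since $\sum_i\eta_i\eta_{i+n}\le\sum_i\eta_i^2$, the first is at most $\sum_n\sup_{|h-n|\le1}k_1(h)\sum_i\eta_i^2$. Their ratio is thus at most
\[
\frac{Cu}s\exp\Big(-\frac{D(D-2z)}{4s}+\frac{D^2}{4u}+\frac D{2u}\Big).
\]
If $s\in[\ell,2\ell]$, the exponent is at most $-3D^2/32\ell+D\le C\ell$. If $D\ge4\ell$ and $s\le\ell$, it is at most $-\ell^2/s$. This proves \eqref{window}.

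\step{Step 2: summation.} Use \eqref{window} with $t_0=0,\ell,2\ell,\dots$; these windows have bounded overlap. The only times not covered lie in $[0,\ell]$ when $r<4\ell$, and in $[T-8\ell,T]$ in the pinned case. For those we use $j_s(z)\le Cv^{-1/2}$, where $v=\min(1,s,T-s)$. This follows from Remark \ref{R:off} on $[s-v,s+v]$, since the midpoint of a bridge of $\Delta$ over that interval is Gaussian with variance $v$. Hence $\int_0^Tj_s(z)\,ds\le e^{C'\ell}$ with $C'$ numerical, and in the free case
\[
\int_0^Tj_s(z)\,ds\le e^{C'\ell}\big(\M(\tau\le T+8\ell)+\1_{r<4\ell}\big).
\]
By exchange,
\[
\M(\tau\le T+8\ell)=2\M(\Delta_{T+8\ell}\le0)\le2\M(\Delta_T\le r/2)+2e^{-r^2/128\ell}.
\]
Choose $a_0=C'+1$. Then $\int_{\ell-1}^\ell-Q'\le Ce^{-(C'+1)\ell}$, and summing over $\ell$ gives both assertions.
\end{proof}

\section{Proof of Lemma \ref{L:block}}\label{S:block}

Suppose that the lemma is false. By symmetry, there is a sequence $T\to\infty$ along which
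\begin{equation}\label{conf}
\E\,G^{0\to0}_{0,2T}(S_{2T}>\varepsilon L)\to0\qquad\text{for every }\varepsilon>0 .
\end{equation}
Smoothing $W$ on a scale that tends to $0$ fast enough preserves \eqref{conf}, so we assume that the covariance is smooth. All limits are taken along this sequence, and $o(\sigma)$ is understood in probability. Let $\mu^{x,\delta}$ be the law of a loop whose starting point is uniform in $[(x-\delta)L,(x+\delta)L]$.

\step{Step 1: the free energy is flat on the scale $\sigma$.} Put
\[
\cA(z,a)=A_{0,T}(z,a)+A_{T,2T}(a,z),\qquad U(I,J)=\log\int_{LI}\int_{LJ}e^{\cA(z,a)}\,da\,dz,
\]
and $U=U([0,1],[0,1])$. We claim that for every nondegenerate compact interval $I$, and every continuous $\psi$ with $|\psi(a)|\le N+|a|$ for some $N$,
\begin{equation}\label{laplace}
\log\int_{LI}\int_\R e^{-(z-a)^2/T+\cA(z,a)+\sigma\psi(a/L)}\,da\,dz
=U+\sigma\max_{z\in I,\,a\in\R}\big(\psi(a)-(z-a)^2\big)+o(\sigma).
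\end{equation}

Let $e^{\Lambda_z(\theta)}$ be the total mass of the measure $e^{-(a-\theta)^2/T+\cA(z,a)}da$. After normalization, this measure is the law of the midpoint of the polymer loop at $z$ with the additional weight $e^{2ua/T}$, where $u=\theta-z$. By shear and \eqref{conf}, it concentrates within $o(L)$ of $\theta$. It is stochastically increasing in $z$ for fixed $u$, and in $u$ for fixed $z$.

Fix integers $M$ and $1/\varepsilon$, and compare with the points $(z,u)$ of a grid of mesh $\varepsilon L$. With probability tending to one, the following holds for almost all $|z|\le ML$ and all $\theta\in\varepsilon L\mathbb Z\cap[-ML,ML]$: at least half of the mass lies in $|a-\theta|\le3\varepsilon L$. For adjacent grid points this gives $\Lambda_z(\theta')\ge\Lambda_z(\theta)-16\varepsilon^2\sigma-\log2$. Hence $|\Lambda_z(\theta)-\Lambda_z(0)|\le17M\varepsilon\sigma$ on the grid, for $T$ large.

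If $J\subset[-M,M]$ has length at least $7\varepsilon$, then
\[
\tfrac12\min_\theta e^{\Lambda_z(\theta)}\le\int_{LJ}e^{\cA(z,a)}\,da\le e^{\varepsilon^2\sigma}\sum_\theta e^{\Lambda_z(\theta)},
\]
with $\theta$ ranging over the grid. Integrate over $z\in LI$. As $\varepsilon$ is arbitrary, $U(I,J)$ does not depend on $J$, up to $o(\sigma)$. The law of $\cA$ is symmetric in its arguments, so the same holds for $I$. Thus $U(I,J)=U+o(\sigma)$, and likewise $\log\int_{LI}e^{\Lambda_z(\pm ML)}dz=U+o(\sigma)$.

Cutting into small rectangles now proves \eqref{laplace} with $a$ restricted to $[-ML,ML]$. To bound the rest, let $I\subset[-M_0,M_0]$ and $M\ge M_0+1$. For $a\ge ML$ we have $(a-z)^2\ge(a-ML)^2+(ML-z)(a-z)$. This range of $a$ therefore contributes at most
\[
\exp\big(U+\sigma[N+M-(M-M_0)^2]+o(\sigma)\big),
\]
which is negligible for large $M$. The range $a\le-ML$ is symmetric.

\step{Step 2: the noise is weak on the scale $L$.} Put $\bar Q=\frac1{2L}\int_0^{2L}Q$. We show that
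\begin{equation}\label{weak}
T\big(\bar Q-Q(KL)\big)=o(\sigma^2)\qquad\text{for every }K\ge2 .
\end{equation}
Let $V^x$ be the logarithm of the integral of $e^{H_{0,2T}}$ with respect to $\mu^{x,1/2}$, restricted to the tube of paths that stay within $L$ of $xL$. By ordering and \eqref{conf}, with probability tending to one this restriction costs at most a factor $2$. So \eqref{laplace} gives $V^x=U+o(\sigma)$ for each $x$.

Fix $x\ge8$ and let $\kappa=\bar Q-Q((x-2)L)$, which we may assume positive. Let $\chi_x$ be the uniform law on $[(x-1)L,(x+1)L]$, and let $D(x)^2$ be the variance of $\int W(1,y)(\chi_x-\chi_0)(dy)$. By the triangle inequality, the monotonicity of $Q$, and $x/2+2\le x-2$,
\[
D(x)^2\le4D(x/2)^2\le8\Big(\iint Q(y-y')\chi_0(dy)\chi_0(dy')-Q((x-2)L)\Big)\le16\kappa .
\]
Hence $\zeta=(T\kappa)^{-1/2}\int W(2T,y)(\chi_x-\chi_0)(dy)$ has variance at most $32$.

Tilting $\Pp$ by $e^\zeta$ adds $(T\kappa)^{-1/2}\int_0^{2T}Q*(\chi_x-\chi_0)(\pi_s)\,ds$ to $H_{0,2T}(\pi)$. This shift is at least $2\sqrt{T\kappa}$ in the tube around $xL$, and at most $-2\sqrt{T\kappa}$ in the tube around $0$. The density of the tilt is bounded in $L^2(\Pp)$, so $V^x-V^0=o(\sigma)$ both before and after the shift. Therefore $\sqrt{T\kappa}=o(\sigma)$, which proves \eqref{weak}.

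\step{Step 3: centering.} Fix a smooth, even, positive definite probability density $\nu$ supported in $[-1,1]$. Put $\nu_L=L^{-1}\nu(\cdot/L)$, $Q_1=Q*\nu_L$ and $Q_2=Q_1*\nu_L$. By positive definiteness and \eqref{weak},
\begin{equation}\label{second}
\|Q_2''\|_\infty\le\|Q_1''\|_\infty=|Q_1''(0)|=\Big|\int\big(Q-Q(2L)\big)\nu_L''\Big|=o\Big(\frac{\sigma^2}{TL^2}\Big).
\end{equation}
Similarly $Q_i(0)=Q(2L)+o(\sigma^2/T)$. So for each $K$, the functions $Q_1,Q_2$ on $[-KL,KL]$ and $Q$ on $[2L,KL]$ all equal $Q(2L)+o(\sigma^2/T)$, uniformly.

Let $N^x=\int\nu_L(y-xL)W(2T,y)\,dy$. It follows that $N^x-N^0=o(\sigma)$. It also follows that the restrictions of the field $H_{0,2T}-N^0$ to the tubes around $0$ and $4L$ have cross covariance $o(\sigma^2)$.

Let $m_T$ be a median of $V^0-N^0$. By Lemma \ref{L:interp}, the two variables $\tanh((V^x-N^0-m_T)/\sigma)$, $x=0,4$, have covariance $o(1)$. Their difference tends to $0$ in probability, so their variances tend to $0$. We conclude that
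\begin{equation}\label{center}
U=N^x+m_T+o(\sigma)\qquad\text{for every }x .
\end{equation}

\step{Step 4: the contradiction.} Only \eqref{laplace}, \eqref{second} and \eqref{center} are used from here on. Realize the process in \eqref{Htilde} as $B(y)=\sigma B_*(y/L)$, where $B_*$ is a fixed process with covariance $(1-|a|)_+$; this is possible because $\sigma^2=L$. Identify a point $y$ with the constant path at $y$. For $\delta\le1/4$ put
\[
F^x=\log\int e^{\tilde H}d\mu^{x,\delta}-\int\nu_L(y-xL)\tilde H(y)\,dy-m_T .
\]
By \eqref{laplace} and \eqref{center}, $F^x/\sigma$ converges in probability to
\[
f(x)=\max_{|z-x|\le\delta,\ a\in\R}\big(B_*(a)-(z-a)^2\big)-\nu*B_*(x).
\]
The variable $N_*=1+\sup_a(|B_*(a)|-|a|)$ has moments of all orders. For $|z|\le2$, a maximizing $a$ satisfies $|a|\le CN_*$. So on $[0,1]$ both $|f|$ and its Lipschitz constant are at most $CN_*$, uniformly in $\delta$. Define
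\[
\mathcal D(x)=\E\big(\tanh(F^x/\sigma)-\tanh(F^0/\sigma)\big)^2,\qquad
\omega_x=\tanh'(F^x/\sigma)\tanh'(F^0/\sigma)\le1 .
\]
Then, with constants independent of $\delta$ and $x\in[0,1]$,
\begin{equation}\label{smoothlimit}
\lim\mathcal D(x)\le Cx^2,\qquad\lim\E\,\omega_x\ge c .
\end{equation}

Now $F^x$ is obtained from $F^0$ by translating all paths by $r=xL$, and its law does not depend on $x$. Lemma \ref{L:interp} and $\sigma^2=L$ give
\[
\tfrac12\mathcal D'(x)=\E\Big[\omega_x\Big\la-\int_0^{2T}Q'(\Delta_s)\,ds-\Gamma'(\Delta_T)+\mathcal R\Big\ra\Big],
\]
where $X,Y$ are the polymers with reference measures $\mu^{x,\delta},\mu^{0,\delta}$ and energy $\tilde H$. With $\Gamma_1=\Gamma*\nu_L$ and $\Gamma_2=\Gamma_1*\nu_L$, the remainder is
\[
\mathcal R=\int_0^{2T}\big[Q_1'(X_s)-Q_1'(Y_s-r)-Q_2'(r)\big]ds+\Gamma_1'(X_T)-\Gamma_1'(Y_T-r)-\Gamma_2'(r).
\]

Let $x\in[3\delta,4\delta]$, so that $\Delta_0\ge\delta L\ge z_0$ for $T$ large. Translation invariance gives $\E\la\Delta_s\ra=r$. By the ordered coupling,
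\[
|\la Q_1'(X_s)-Q_1'(Y_s-r)\ra|\le\|Q_1''\|_\infty\big(\la\Delta_s\ra+r\big),
\]
and similarly for $\Gamma_1$. Using \eqref{second} and $\|\Gamma_i''\|_\infty\le C/L$, we get $\E|\la\mathcal R\ra|\le Cr/L=Cx$.

For the main terms, \eqref{sign} and Proposition \ref{P:lower} give the lower bound
\[
c_0\,\E[\omega_x\la\1_{\tau\le T}\ra]+\E[\omega_x\la\1_{\tau>T,\ \Delta_T<L}\ra].
\]
By \eqref{sign} again, $\E\la\1_{\tau>T,\ \Delta_T\ge L}\ra\le\E\la\Delta_T\ra/L=x$. Altogether,
\[
\tfrac12\mathcal D'(x)\ge c_0\,\E\,\omega_x-Cx .
\]
Integrate over $[3\delta,4\delta]$, use $\mathcal D(3\delta)\ge0$, and apply \eqref{smoothlimit}. We obtain $C\delta^2\ge c\delta$, which is false for small $\delta$. This proves Lemma \ref{L:block}, and hence Theorem \ref{T1}.\hfill$\Box$

\begin{remark}
Suppose that $Q(x)\asymp|x|^{-\theta}$ at infinity with $\theta<1/2$, and let $\alpha=3/(4+\theta)$. Steps 1 and 2 apply unchanged with $L=T^\alpha$ and $\sigma=L^2/T$. Since $TL^{-\theta}=\sigma^2$, relation \eqref{weak} with $K$ large is already a contradiction. So Theorem \ref{T1} holds with $2/3$ replaced by $\alpha$ and $3/2$ by $1/\alpha$. For monotone $Q$, this is an almost sure version of the bound in \cite{La}.
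\end{remark}

\section{Fluctuation estimates}\label{S:fluct}

Hypothesis \ref{H2} is assumed from now on.

\subsection{Increments of the free energy}

For all $T>0$ and $|\lambda|\le4$, each of the functions $\Phi=g_{0,T}$, $A_{0,T}(\cdot,y)$ and $A_{0,T}(y,\cdot)$ satisfies
\begin{equation}\label{incr}
\E\,e^{\lambda(\Phi(x)-\Phi(x'))}\le e^{C\lambda^2|x-x'|}.
\end{equation}
To see this, first let $Q$ be smooth. Moving the starting point by $r$ adds $r\phi$ to the path, where $\phi=1$ for a free end and $\phi(s)=1-s/T$ for a pinned end. Take $\omega$ proportional to $e^{\lambda(\Phi(r)-\Phi(0))}$. Lemma \ref{L:interp} and the equality case of \eqref{sign} give
\begin{equation}\label{deriv}
\frac d{dr}\log\E\,e^{\lambda(\Phi(r)-\Phi(0))}=\lambda^2\,\M\Big(\int_0^T-\phi(s)Q'(\Delta_s)\1_{\tau>s}\,ds\Big)\le\lambda^2J .
\end{equation}
Now apply Proposition \ref{P:upper}. Time reversal treats the third function, and Fatou's lemma removes the smoothing. By Cauchy--Schwarz, \eqref{incr} also holds for $A_{0,T}$ as a function on $\R^2$, when $|\lambda|\le2$.

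\begin{lemma}\label{L:max}
Let $\Phi$ be a field on $\R$ or $\R^2$ that satisfies \eqref{incr} for $|\lambda|\le1$. Let $\gamma$ be a probability measure on a cube of side $\rho$ containing a point $x_0$. Then, for $0<\lambda\le c$,
\[
\E\Big(\int e^{\Phi-\Phi(x_0)}d\gamma\Big)^\lambda\le Ce^{C\lambda^2\rho}.
\]
\end{lemma}

\begin{proof}
We may take $\rho=2^K$ with $K\ge0$. Choose a base point in each dyadic subcube of side $2^k$, $0\le k\le K$, with $x_0$ for the whole cube. For $k<K$ let $M_k$ be the maximum, over cubes of side $2^k$, of the increment of $\Phi$ from the base point of the parent to that of the cube. Let $M_*=\log\int e^{\Phi(x)-\Phi(\bar x)}\gamma(dx)$, where $\bar x$ is the base point of the unit cube containing $x$. The integral in the statement is at most $\exp(M_*+\sum_kM_k)$. Also $\E e^{M_*}\le C$, and $\E e^{aM_k}\le4^{K-k}e^{Ca^22^k}$ for $0\le a\le1$.

Put $\alpha_k=c'2^{(k-K)/4}$, with $c'$ so small that $\sum\alpha_k\le1/2$. If $\lambda\le\alpha_0$, H\"older's inequality with exponents $2$ and $1/\alpha_k$ gives the bound
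\[
C\exp\sum_{k<K}\big(\alpha_k(K-k)\log4+C\lambda^22^k/\alpha_k\big)\le Ce^{C\lambda^2\rho}.
\]
If $\lambda>\alpha_0$, split the integral into unit cubes and use $(\sum a_i)^\lambda\le\sum a_i^\lambda$. Each term has mean at most $Ce^{C\lambda^2\rho}$, by Cauchy--Schwarz. There are at most $\rho^2\le Ce^{\lambda^2\rho}$ terms, because $\lambda^2\rho\ge c\sqrt\rho$.
\end{proof}

\subsection{Upper bounds on the displacement}

\begin{proposition}\label{P:trans}
Let $u,\rho>0$, and let $G$ be either $G^{0\to0}_{0,u}$ or $G_t$ with $t\ge u$. For $0<\lambda\le c\min(1,\rho/u)$,
\[
\E\big[G(S_u>\rho)^\lambda\big]\le Ce^{-c\lambda\rho^2/u}.
\]
In particular $\E\,G(S_u>\rho)\le C\exp(-c\min(\rho^3/u^2,\rho^2/u))$.
\end{proposition}

\begin{proof}
We may assume that $\lambda\rho^2/u\ge1$. Consider first a single position: $b_u$ under $G_t$, or $b_{u/2}$ under the bridge. Its law is proportional to $e^{\Phi-\Phi(0)}d\gamma$. Here $\gamma$ is a centered Gaussian law of variance at most $u$, and $\Phi$ is a sum of two independent functions satisfying \eqref{incr}. By Jensen's inequality,
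\begin{equation}\label{jensen}
\E\Big(\int e^{\Phi-\Phi(0)}d\gamma\Big)^{-2\lambda}\le\int e^{C\lambda^2|x|}\gamma(dx)\le2e^{C\lambda^4u}.
\end{equation}
Apply Lemma \ref{L:max} on the sets $j\rho<|x|\le(j+1)\rho$ and use Cauchy--Schwarz. The $\lambda$th moment of the polymer probability of $\{|x|>\rho\}$ is at most
\[
C\sum_{j\ge1}\exp\big(-\lambda j^2\rho^2/2u+C\lambda^2j\rho+C\lambda^4u\big)\le Ce^{-c\lambda\rho^2/u}.
\]

For the supremum of the bridge, let $\rho_0=0$ and $\rho_{k+1}=\rho_k+2^{-k/4}\rho/10$, so that $\rho_k<\rho$. If the path exceeds $\rho$, there is a dyadic interval of some length $2^{-k}u$ at whose ends the path is at most $\rho_k$, and at whose midpoint it exceeds $\rho_{k+1}$. By ordering, this has probability at most that for the polymer bridge from $\rho_k$ to $\rho_k$ on that interval. The previous bound gives
\[
\E\big[G(\sup b>\rho)^\lambda\big]\le C\sum_{k\ge0}2^k\exp(-c2^{k/2}\lambda\rho^2/u)\le Ce^{-c\lambda\rho^2/u}.
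\]
The infimum is symmetric. For $G_t$, either $|b_u|>\rho/2$, or by ordering the path on $[0,u]$ lies stochastically between the bridges from $-\rho/2$ to $-\rho/2$ and from $\rho/2$ to $\rho/2$.
\end{proof}

The next estimate is uniform in the length of the polymer.

\begin{proposition}\label{P:unif}
For $T^{-1/3}\le\theta\le1$,
\[
\Pp\Big(\sup_{t\le T}\la S_t\ra_t>C\theta T\Big)\le Ce^{-c\theta^3T}.
\]
\end{proposition}

\begin{proof}
Let $\Xi_t=\log\la e^{\theta S_t}\ra_t\ge\theta\la S_t\ra_t$, let $(\mathcal F_t)$ be the filtration of $W$, and let $\lambda=c\theta$ with $c$ small. For $t\le T$, the function $\hat g=g_{t,T}-g_{t,T}(0)$ is centered and independent of $\mathcal F_t$, and
\[
\Xi_T\ge\log\la e^{\theta S_t+\hat g(b_t)}\ra_t-\log\la e^{\hat g(b_t)}\ra_t .
\]
By Jensen's inequality, the first logarithm has conditional mean at least $\Xi_t$. By Cauchy--Schwarz, the second is at most $\frac12\Xi_t+\frac12\log\la e^{2\hat g(b_t)-\theta|b_t|}\ra_t$. Splitting according to the integer part $j$ of $\theta^2|b_t|$ and using Lemma \ref{L:max}, we find
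\[
\E\big[\la e^{2\hat g(b_t)-\theta|b_t|}\ra_t^\lambda\,\big|\,\mathcal F_t\big]\le C\sum_{j\ge0}e^{-j\lambda/\theta+C(j+1)\lambda^2/\theta^2}\le C .
\]
Hence $\Xi_t\le2\E[\Xi_T|\mathcal F_t]+C/\theta$, and $1/\theta\le\theta^2T$. On the other hand, Proposition \ref{P:trans} gives
\[
\E\,e^{\lambda\Xi_T}\le\sum_{j\ge0}e^{\lambda(j+1)\theta^2T}\,\E\big[G_T(S_T>j\theta T)^\lambda\big]\le Ce^{C\lambda\theta^2T}.
\]
Doob's inequality for the submartingale $\exp(\lambda\E[\Xi_T|\mathcal F_t])$ concludes the proof.
\end{proof}

\subsection{Fluctuations of the free energy at one point}

\begin{proposition}\label{P:one}
Let $A=A_{0,T}(0,0)$ and $m=\E A$. For $T$ large, $\E\,e^{4|A-m|/\sigma}\le C$. Moreover, for each $K$ there is $c_K>0$ such that $\Pp(A\ge m+K\sigma)\ge c_K$ for all large $T$.
\end{proposition}

\begin{proof}
\emph{Step 1: the upper bound.} We may assume that $Q$ is smooth. Let $g=g_{0,T}$ and $\lambda=8/\sigma$, and use \eqref{deriv} with free ends. By Cauchy--Schwarz, \eqref{incr} and Proposition \ref{P:trans},
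\[
\M(\Delta_T\le r/2)\le C\exp\big(C\lambda^2r-c\min(r^3/T^2,r^2/T)\big).
\]
Proposition \ref{P:upper} then gives $\int_0^\infty J\,dr\le CL$, so $\E e^{\lambda(g(r)-g(0))}\le C$ for all $r$. As $r\to\infty$ the two energy fields become independent, because $Q(\infty)=0$. Thus $\E e^{\lambda g(0)}\,\E e^{-\lambda g(0)}\le C$, and by Jensen's inequality $\E e^{\lambda|g(0)-\E g(0)|}\le C$.

Next, $g(0)-A=\log\int e^{A_{0,T}(0,y)-A}p_T(y)\,dy$. Use \eqref{jensen} for the lower tail, and Lemma \ref{L:max} on the sets $jL\le|y|<(j+1)L$ for the upper tail. This gives $\E e^{\lambda|g(0)-A|}\le C$, and the first assertion follows.

\step{Step 2: $\E|A-m|\ge c\sigma$.} Otherwise $\E|A-m|=o(\sigma)$ along a sequence, and this persists after a fine enough smoothing. We check the three inputs of Step 4 in Section \ref{S:block}.

Jensen's inequality gives $U(I,J)\ge2m+o(\sigma)$. For the converse, cut $LI\times LJ$ into squares of side $\varepsilon L$. At each corner $\cA=2m+o(\sigma)$. By Lemma \ref{L:max}, the logarithm of the average of $e^{\cA}$ over a square exceeds the corner value by $\eta\sigma$ with probability at most $Ce^{-c\eta^2/\varepsilon}$. A union bound with $\varepsilon$ small yields $U(I,J)=2m+o(\sigma)$.

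By Step 1 and Lemma \ref{L:max}, $\E\exp((U(I,[j,j+1])-2m)/\sigma)$ is bounded uniformly in $j$. So large values of $|a|/L$ are negligible in \eqref{laplace}, which therefore holds. Since $Q$ is integrable, $T\bar Q=O(\sigma)$. This gives \eqref{second} and $N^x=o(\sigma)$, hence \eqref{center} with $m_T=2m$. Step 4 of Section \ref{S:block} now yields a contradiction.

\step{Step 3: convexity.} Ehrhard's inequality \cite{Eh} states that the standard Gaussian measure on $\R^n$, composed with the inverse of the normal distribution function, is concave under Minkowski combinations of convex sets. Applied to sublevel sets, it shows that a convex function of a Gaussian vector has the law of $\varphi(\mathcal N)$, with $\mathcal N$ standard normal and $\varphi$ convex and non-decreasing. This property passes to limits in law. By the approximation used in Lemma \ref{L:interp}, it holds for $\xi=(A-m)/\sigma$.

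Step 1 gives $\E\xi^2\le C$ and $|\varphi(0)|\le C$. If $\varphi(2y)\le K$ for some $y>0$, the slope of $\varphi$ on $(-\infty,y]$ is at most $(K+C)/y$. Then
\[
c\le\E|\xi|\le2\E|\xi-\varphi(0)|\le2(K+C)/y+C\,\Pp(\mathcal N>y)^{1/2}.
\]
This is impossible for some large $y=y(K)$, so we may take $c_K=\Pp(\mathcal N\ge2y)$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S:end}

The lower bound on the $\liminf$ and the upper bound in \eqref{tail1} follow from \eqref{main1} and \eqref{sb}. Proposition \ref{P:unif} gives the upper bound in \eqref{tail2}. Taking $T=2^k$ and $\theta=(C'\log k/T)^{1/3}$ with $C'$ large, it also gives the upper bound on the $\limsup$, by the Borel--Cantelli lemma. The four remaining bounds come from one construction, whose proof is postponed to the end of the section.

\begin{proposition}\label{P:corr}
There are $C_0$ and $T_0$ such that the following holds for $T\ge T_0$, $n\ge1$ and $v\in\{0,L/T\}$. There is an event of probability at least $e^{-C_0n}$, determined by the environment on $[0,nT]$, such that for each $x\in[-L,L]$, almost surely on this event, the polymer $G^x$ of length $nT$ started at $x$ satisfies
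\[
G^x\Big(\sup_{s\le nT}|b_s-vs|>C_0L\Big)\le4n^2e^{-\sigma}.
\]
\end{proposition}

To pass from polymer probabilities to means, note that by Remark \ref{R:off}
\begin{equation}\label{mean}
\la S_t\ra_t\le\rho+t^2G_t(S_t>\rho)+1\qquad\text{for all }\rho>0,
\end{equation}
outside an event of probability at most $Ce^{-t^2}$. Indeed $\E\la S_t\1_{S_t>t^2}\ra_t\le Ce^{-t^2}$.

For the lower bound in \eqref{tail1}, take $n=\lceil C'x^{3/2}\rceil$, $T=t/n$ and $v=0$. Then \eqref{mean} gives $\la S_t\ra_t\le2C_0L\le t^{2/3}/x$ if $C'$ is large. For the lower bound in \eqref{tail2}, take $n=\lceil C'x^3\rceil$, $T=t/n$ and $v=L/T$. Then $\la S_t\ra_t\ge nL/4=n^{1/3}t^{2/3}/4\ge xt^{2/3}$. In both cases $\sigma\ge ct^{1/12}$, so $4n^2e^{-\sigma}$ is smaller than any power of $t$.

For the almost sure bounds, let $t_k=e^{k^2}$, $n_k=\lceil(\log k)/C_0\rceil$ and $T_k=(t_k-t_{k-1})/n_k$, with the corresponding $L_k,\sigma_k$. Apply Proposition \ref{P:corr} on $[t_{k-1},t_k]$. The resulting events are independent and have probabilities at least $c/k$. So for each of the two choices of $v$, infinitely many of them occur almost surely.

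Proposition \ref{P:trans}, with $u=t_{k-1}$ and $\rho=L_k$, shows that
\[
G_{t_k}(S_{t_{k-1}}>L_k)\le e^{-c\sigma_k}
\]
outside an event of probability $C\exp(-c(T_k/t_{k-1})^2)$. These probabilities are summable. Hence this bound and \eqref{mean} at time $t_k$ hold for all large $k$, almost surely. Conditioning on $b_{t_{k-1}}$, we find that each of the inequalities
\[
\la S_{t_k}\ra_{t_k}\le2C_0L_k,\qquad\la S_{t_k}\ra_{t_k}\ge n_kL_k/4
\]
holds infinitely often. Since $n_k\asymp\log\log t_k$ and $L_k\asymp(t_k/n_k)^{2/3}$, Theorem \ref{T2} follows.\hfill$\Box$

\subsection{Proof of Proposition \ref{P:corr}}

By shear and Girsanov's theorem, $b_s-vs$ is a polymer in an environment with the law of $W$, with terminal weight $e^{-vy}$. We work with this polymer, call it $b$ again, and show that it stays near $0$. Note that $vL\le\sigma$. The $j$th \emph{block} is the interval $[(j-1)T,jT]$. We write $Z_j,A_j$ for its kernels, and drop $j$ when a single block is considered. Throughout, $T$ is large compared with all the constants chosen.

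\step{Step 1: coarse graining.} Let $M\ge4$ be an integer. To an index $i>M$ attach the interval $((i-1)L,iL]$ with Lebesgue measure, and to $i=M$ attach the point $ML$ with unit mass. For $i,i'\ge M$, let $\|Z\|_{i,i'}$ be the norm of $Z$ in $L^2$ of the product of the two measures, and put
\[
\zeta(i,i')=\big(e^{-m}\|Z\|_{i,i'}\big)^{1/\sigma},\qquad D(i)=\sum_{i'\ge M}e^{2|i-i'|}\zeta(i,i').
\]
The factor $p_T$ in $Z$, Lemma \ref{L:max} and Proposition \ref{P:one} give $\E\zeta(i,i')^2\le Ce^{-(|i-i'|-1)_+^2}$. Hence $(\E D(i)^2)^{1/2}\le C_*$, where $C_*\ge1$ depends on neither $i$ nor $M$. Fix
\[
K=\log(32C_*),\qquad c_*=c_{K+4}/2 .
\]

\step{Step 2: a favorable center does not help distant paths.} Let $A^\circ\le A(0,0)$ be obtained by restricting the paths to $|b|\le ML/4$. Let $\varphi$ be smooth and non-decreasing, equal to $0$ on $\R_-$ and to $1$ on $[1,\infty)$, and put
\[
\chi=\varphi\big((A^\circ-m)/\sigma-K-2\big).
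\]
We claim that $M$ can be fixed so that
\begin{equation}\label{decouple}
\E\chi\ge c_*,\qquad\E[\chi D(i)]\le2C_*\,\E\chi\quad\text{for all }i\ge M .
\end{equation}
By Proposition \ref{P:trans}, $\Pp(A^\circ\ge A(0,0)-\log2)\to1$ as $M\to\infty$, uniformly in $T$. With Proposition \ref{P:one} this gives the first inequality.

For the second, define $\zeta^\circ$ and $D^\circ$ by restricting the paths to $b\ge ML/2$. Let $\mathcal O$ be the event that $G^{ML\to ML}(\inf b\ge ML/2)\ge1/2$. By ordering, $D(i)\le2^{1/\sigma}D^\circ(i)$ on $\mathcal O$. Also $\E[D(i)\1_{\mathcal O^c}]\le C_*\Pp(\mathcal O^c)^{1/2}\le c_*/2$ for $M$ large.

The square of the restricted norm is a partition function for pairs of paths. Their energy has covariance at most $2TQ(ML/4)$ with that of any path contributing to $A^\circ$. Lemma \ref{L:interp} therefore gives
\[
|\mathrm{Cov}(\chi,\zeta^\circ(i,i'))|\le CT\sigma^{-2}Q(ML/4)\,\E\zeta^\circ(i,i').
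\]
Thus $\E[\chi D^\circ(i)]\le C_*(\E\chi+o(1))$ as $T\to\infty$, uniformly in $i$, and \eqref{decouple} follows.

\step{Step 3: the event.} Call a block \emph{good} if $\chi>0$ and the following conditions hold.
\begin{itemize}
\item[(a)] The average of $A$ over $[0,1]^2$ is at least $A(0,0)-\sigma$.
\item[(b)] The averages of $A(\pm ML,\cdot)$ and $A(\cdot,\pm ML)$ over $[0,1]$ are at least $m-C_1\sigma$.
\item[(c)] $G^{M_1L\to M_1L}(\sup b>M_2L)\le e^{-\sigma}$, and likewise for the mirror image.
\end{itemize}
Choose $C_1$ large. Then set $C_2=2(C_1+K+(M+1)^2+1)$ and $M_1=\lceil2M+C_2+3\rceil$, and finally choose $M_2$ large. By \eqref{incr} and Propositions \ref{P:one} and \ref{P:trans}, this can be done so that the probability that one of (a), (b), (c) fails is at most $c_*/4$.

Define $a_0(i)=0$ and, for $i'\ge M$,
\[
a_{j}(i')=e^{-K}\Big(e^{2(i'-M)}\zeta_{j}(M,i')+\sum_{i>M}a_{j-1}(i)e^{2|i-i'|}\zeta_{j}(i,i')\Big).
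\]
Thus $a_j(i')$ is a sum over sequences of indices that start from $M$ at some earlier time, stay above $M$ at the intermediate times, and reach $i'$ at time $j$. Each step from $i$ to $i''$ carries the factor $e^{-K+2|i-i''|}\zeta(i,i'')$. Let $\Sigma_j=\sum_ia_j(i)$, and let $\Sigma_j^-$ be the same quantity on the negative half-line.

If $\Sigma_{j-1}+\Sigma^-_{j-1}\le1$, then \eqref{decouple} and the choice of $K$ give
\[
\E\big[\chi_j(\Sigma_j+\Sigma_j^-)\,\big|\,\mathcal F_{(j-1)T}\big]\le8C_*e^{-K}\E\chi=\tfrac14\E\chi .
\]
Since $0\le\chi\le1$, the conditional probability that block $j$ is good and $\Sigma_j+\Sigma_j^-\le1$ is then at least $\frac34\E\chi-c_*/4\ge c_*/2$. Our event is that this happens for every $j\le n$. It has probability at least $(c_*/2)^n$.

\step{Step 4: confinement.} Suppose that $b_{jT}>M_1L$ for some $j$. Let $j_1$ be the last earlier index at which the position is at most $ML$, and let $j_2$ be the first such later index, if there is one.

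Consider given $j_1,j_2$. By ordering, the polymer probability of this scenario is at most the probability, under $G^{ML\to ML}_{j_1T,j_2T}$, that all the intermediate positions $b_{jT}$ exceed $ML$ and one of them exceeds $M_1L$. Write the latter as a ratio $Z'/Z''$ of partition functions.

To bound $Z''$ from below, restrict the intermediate positions to $[0,1]$ and use Jensen's inequality. In a good block the average of $A$ over $[0,1]^2$ is at least $m+(K+1)\sigma$, and $p_T\ge e^{-\sigma}$ on $[-1,1]$. Using (b) for the first and last blocks, we obtain
\[
(Z'')^{1/\sigma}\ge e^{(m/\sigma+K)(j_2-j_1)-C_2}.
\]
To bound $Z'$, sum over the sequences of indices visited. By Cauchy--Schwarz, each term is at most the product of the norms $\|Z_j\|_{i,i'}$. Each sequence has total variation at least $M_1-M$. Since $y\mapsto y^{1/\sigma}$ is subadditive,
\[
(Z')^{1/\sigma}\le e^{(m/\sigma+K)(j_2-j_1)}\,e^{-2(M_1-M)}\,\Sigma_{j_2}.
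\]
Hence $Z'/Z''\le e^{-\sigma}$.

If there is no $j_2$, compare in the same way with the polymer started from $ML$ at time $j_1T$, with terminal weight $e^{-vy}$. The lower bound on $Z''$ holds with $j_2=n$. On the interval with index $i$, or on its mirror image, the terminal weight has $L^2$ norm at most $e^{\sigma(i+1)}$, and $i-M$ is at most the total variation of the sequence. So the upper bound on $Z'$ holds with $e^{M+1-(M_1-M)}$ in place of $e^{-2(M_1-M)}$. Again $Z'/Z''\le e^{-\sigma}$, by the choice of $M_1$.

The negative half-line is treated identically. Summing over $j_1$ and $j_2$, the polymer probability that $|b_{jT}|>M_1L$ for some $j$ is at most $2n^2e^{-\sigma}$. If this does not happen, ordering and (c) bound the probability of leaving $[-M_2L,M_2L]$ within some block by $2ne^{-\sigma}$. The proposition follows with $C_0=\max(M_2,\log(2/c_*))$.\hfill$\Box$

\end{document}
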